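# Quantum aging without an ansatz in the dissipative $p$-spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum spherical $p$-spin glass, $p\ge3$, ages when it is strongly coupled to an Ohmic bath at a low positive temperature. We start from the closed-time path equations and assume nothing about the long-time form of their solution. At all late times outside a set of density zero, (i) the fast motion is stationary, obeys the quantum fluctuation-dissipation theorem and decays to a marginally stable plateau, and (ii) the memory of every fixed earlier time is lost. The slow response is classical, and its mean effective temperature is the one predicted by Cugliandolo and Lozano. The mass, which controls the zero-point motion, is arbitrary.

---

A glass relaxes quickly within a state and ever more slowly between states. Cugliandolo and Kurchan found this structure in the classical spherical $p$-spin model [1]. Their solution assumes that the two time scales separate and that the system eventually forgets any given time, a property called weak ergodicity breaking. The second assumption is not automatic: numerical work indicates that it can fail in mixed models [2]. Rigorous results on the classical problem include the derivation of the equations, aging for $p=2$, equilibration at high temperature [3], and the threshold energy in the limit $T\to0$ [4].

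Cugliandolo and Lozano extended the scenario to a quantum system in contact with a bath [5]. From an aging ansatz and numerical integration they obtained a marginal plateau and an effective temperature. Later work reproduced their transition line with replicas and TAP equations and studied the effect of the bath [6], explained why the slow dynamics is classical [7], and followed quantum annealing numerically [8]. These analyses rest on an assumed long-time structure, an imposed marginality condition, or finite-time numerics. We know of no proof of aging in this quantum model.

This paper has four aims, all at $T>0$:

(i) to derive the quantum fluctuation-dissipation theorem (QFDT) of the fast regime from the second law;

(ii) to prove time-translation invariance (TTI) of that regime;

(iii) to prove marginality and weak ergodicity breaking;

(iv) to obtain the asymptotic energy and the effective temperature.

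The model is
$$
H=\frac{\boldsymbol\Pi^2}{2m}+\frac{\mu(t)}2\boldsymbol\phi^2+V(\boldsymbol\phi),\qquad 
V=\sum_{i_1<\dots<i_p}J_{i_1\dots i_p}\phi_{i_1}\cdots\phi_{i_p},\tag{1}
$$
with centered Gaussian couplings of variance $J^2p!/(2N^{p-1})$. We put $f(x)=J^2x^p/2$, $\beta=1/T$ and $\hat w(\omega)=\int e^{i\omega\tau}w(\tau)d\tau$.

Each spin has its own bath of oscillators. The friction kernel is $\Gamma(\tau)=\theta(\tau)(2\gamma\Lambda/\pi)K_0(\Lambda\tau)$, and the noise correlator $B$ is given by
$$
\gamma_\omega={\rm Re}\,\hat\Gamma=\frac{\gamma}{\sqrt{1+\omega^2/\Lambda^2}},\qquad 
\hat B=\frac{2\hbar\omega\gamma_\omega}{1-e^{-\beta\hbar\omega}} .\tag{2}
$$
This cutoff is softer than the exponential one of Ref. [5]. It ensures that the even part of $\hat B$, namely $S=\hbar\omega\gamma_\omega\coth(\beta\hbar\omega/2)$, has a positive infimum $b$. The ratio $b/\gamma T$ depends only on $\beta\hbar\Lambda$.

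For $t<0$ the couplings are off, and spins and baths are in equilibrium with the value $\mu_0>0$ that fulfils the spherical constraint. The couplings are switched on at $t=0$. The correlation $C$ and the response $R$ combine into
$$
G(t,s)=N^{-1}[\langle\boldsymbol\phi(t)\cdot\boldsymbol\phi(s)\rangle]_J=C(t,s)-\tfrac{i\hbar}2[R(t,s)-R(s,t)].
$$
Let $D=f'(G)$ and $\Sigma=-(2/\hbar)\theta(t-s)\,{\rm Im}\,D$ for $t,s\ge0$, and let both vanish otherwise. The large-$N$ equations [5] are
$$
(m\partial_t^2+\Gamma\partial_t+\mu-\Sigma)R=1,\qquad G=R(B+D)R^{\sf T},\qquad G(t,t)=1.\tag{3}
$$
Here $R$ is retarded, and products of kernels are integrals over the intermediate time. The potential energy per spin is ${\cal E}(t)=(2/\hbar)\,{\rm Im}\int_0^tf(G(t,s))ds$, and the gap equation is
$$
\mu(t)=m\,\partial_t\partial_sC|_{s=t}-p\,{\cal E}(t)+\int_{-\infty}^t\big[R(t,s)\,{\rm Re}B(t-s)-\Gamma(t-s)\partial_sC(t,s)\big]ds.\tag{4}
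$$
We study the solution with continuous $\mu$. Picard iteration constructs it locally, and the bounds of Lemma 1 below prevent blow-up.

With $\nu_n=2\pi nT/\hbar$, define
$$
Z=\sum_{n\ge1}\frac{2T}{m\nu_n^2+\nu_n\hat\Gamma(i\nu_n)}\le\frac{\hbar^2}{12mT},\qquad T_*=J\sqrt{\frac{p}{8(p-1)}} .
$$

**Theorem.** Let $p\ge3$ and $m,J,\gamma,\Lambda,T,\hbar>0$. There is an $\epsilon_0>0$, depending only on $p$ and $\beta\hbar\Lambda$, for which the following holds. Suppose that
$$
\hbar J(J+T)\le\epsilon_0\,\gamma T^2 .\tag{5}
$$
Then there is a set ${\cal N}$ of times of density zero such that every sequence $t_w\to\infty$ avoiding ${\cal N}$ has a subsequence with properties (i) and (ii).

(i) *Stationary regime.* Locally uniformly,
$$
C(t_w+t,t_w+s)\to q+C_{\rm st}(t-s),\qquad R(t_w+t,t_w+s)\to R_{\rm st}(t-s),
$$
with $C_{\rm st}(\infty)=0$. The limit obeys the QFDT and the quantum mode-coupling equation,
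$$
\hat C_{\rm st}=\hbar\coth\frac{\beta\hbar\omega}2\,{\rm Im}\hat R_{\rm st},\qquad 
\hat R_{\rm st}(z)^{-1}=-mz^2-iz\hat\Gamma(z)+\mu_\infty-\hat\Sigma_{\rm st}(z)\quad({\rm Im}\,z>0).\tag{6}
$$
The susceptibility $\chi=\int_0^\infty R_{\rm st}$ is finite and positive. The plateau satisfies
$$
q=0\ \ \text{or}\ \ \chi^2f''(q)=1,\qquad\qquad q^p\ge(1-Z)_+^p-T/T_* .\tag{7}
$$
If ${\cal G}(y)$ is the continuation of the limiting $G(t,s)$ to $s=t+iy$, then
$$
-{\cal E}(t_w)\to(p-2)\chi\,\frac{J^2q^{p-1}}2+\frac1\hbar\int_0^{\beta\hbar}[f({\cal G}(y))-f(q)]\,dy.\tag{8}
$$

(ii) *Aging regime.* For every fixed $s$, $C(t_w,s)\to0$ and $R(t_w,s)\to0$. Let $C_L(s)$ and $R_L(s)$ be the averages of $C(t,s)$ and $R(t,s)$ over $t_w\le t\le t_w+L$. In the limit $t_w\to\infty$ followed by $L\to\infty$, we have $\int R_L^2\,ds\to0$ and, if $q>0$,
$$
\frac{\int_0^{t_w}f'(C_L)\,R_L\,ds}{\int_0^{t_w}f'(C_L)\,\partial_sC_L\,ds}\ \longrightarrow\ \frac1{T_{\rm eff}}=\frac{(p-2)\chi}{q}.\tag{9}
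$$

Thus the system ages whenever (5) holds and $T<T_*(1-Z)_+^p$. The correlation tends to $q>0$ if the waiting time diverges first, and to zero if the later time does. Since $Z\to0$ as $\gamma\to\infty$, this happens for every $m$, $\hbar$, $\Lambda$ and $0<T<T_*$ once the friction is large enough. The marginality condition in (7) and the value in (9) are the predictions of Ref. [5].

We now give the proof. Two ideas come from classical work: entropy production controls violations of the fluctuation-dissipation theorem [9], and $\int\sqrt{f''}$ is the energy threshold for stable algorithms [4,10]. The quantum forms needed here are proved below.

We write $\lambda=\pi T/\hbar$. Constants $M$ may depend on all parameters but not on time. Constants $A$ depend only on $p$ and $\beta\hbar\Lambda$. A function in place of a time argument denotes smearing, as in $R(k,s)=\int k(t)R(t,s)dt$.

**(1) *A Hilbert space for the equations.*** Let ${\cal H}_B=L^2(\mathbb R)$ and $\zeta(w)=\sigma*w$ with $\hat\sigma=\hat B^{1/2}$. For real $w,w'$ we have $\langle\zeta(w),\zeta(w')\rangle=wBw'$.

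Let ${\cal H}$ be the completed union of the spaces ${\cal H}^{(0)}={\cal H}_B$ and ${\cal H}^{(d+1)}={\cal H}_B\oplus{\rm Sym}^{p-1}{\cal H}^{(d)}$. Then ${\cal H}={\cal H}_B\oplus{\rm Sym}^{p-1}{\cal H}$. The map $\Phi(v)=(pJ^2/2)^{1/2}v^{\otimes(p-1)}$ into the second summand satisfies $\langle\Phi(v),\Phi(v')\rangle=f'(\langle v,v'\rangle)$.

Solve by iteration
$$
\varphi(t)=\zeta(R(t,\cdot))+\int_0^\infty R(t,s)\Phi(\varphi(s))\,ds.\tag{10}
$$
The Gram kernel of $\varphi$ obeys the Volterra equation (3) for $G$, so it equals $G$. Hence $\|\varphi\|=1$, $|G|\le1$ and $|R|\le2/\hbar$.

For any $v\in{\cal H}$ put
$$
z_v(s)=\langle v,\varphi(s)\rangle,\qquad U_{t_0}[v]=-\frac2\hbar\,{\rm Im}\int_0^{t_0}f(z_v(s))\,ds .
$$
In particular ${\cal E}(t)=-U_t[\varphi(t)]$. For $v=\varphi(k)$ with $k$ real, put $R_v=R(k,\cdot)$. The two components of (10) give
$$
b\int R_v^2\,ds\le\|\zeta(R_v)\|^2\le\|v\|^2,\qquad\langle\Phi(v),v\rangle=\int_0^\infty R_vf'(z_v)\,ds.\tag{11}
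$$

Suppose that $k$ is supported in $[t_0,t_0+L]$. Then ${\rm Im}\,z_v=-\hbar R_v/2$ for $s\le t_0$. Since ${\rm Im}f(z)/{\rm Im}\,z$ is the mean of $f'$ on the segment $[\bar z,z]$,
$$
\Big|U_{t_0}[v]+{\rm Re}\int_{t_0}^\infty R_vf'(z_v)ds-{\rm Re}\langle\Phi(v),v\rangle\Big|\le\frac\hbar2\int_0^{t_0}R_v^2f''(|z_v|)\,ds.\tag{12}
$$
With (11), this gives $|U_{t_0}[v]|\le M_L\|v\|^p$. In particular $|{\cal E}|\le M$. By polarization, a bound of the same kind holds for the symmetric form with kernel
$$
U_{t_0}(t_1,\dots,t_p)=\frac{iJ^2}{2\hbar}\int_0^{t_0}\Big[\prod_jG(t_j,s)-{\rm c.c.}\Big]ds,\qquad t_j\ge t_0 .
$$

**(2) *The second law.*** Let $R_0$ be the response of the uncoupled system, $\rho_0=R_0-R_0^{\sf T}$, and $x(t)=\zeta(R_0(t-\cdot))$. Equation (10) is equivalent to
$$
\varphi=x+R_0\,g,\qquad g=\theta(t)\,[\Phi(\varphi)+\Sigma\varphi-(\mu-\mu_0)\varphi].\tag{13}
$$
The free field $x(w)$, observed at time $t$ in the interaction picture, is represented by
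$$
X_w=x(w)+\int_0^t(w\rho_0)(s)g(s)\,ds .
$$
The choices $w=\delta_t$ and $w=-\delta_t'$ give $\varphi(t)$ and $\dot\varphi(t)$.

Call $k$ a *packet* if it is real, smooth, compactly supported and has zero integral. Take $\hat w=i\hat k/(2\omega\gamma_\omega\hat R_0)$, so that $w\rho_0=kR_0$. For $t$ later than the support of $k$, $X_w$ becomes
$$
Y_k=\varphi(k)+\zeta(y_k),\qquad\hat y_k=\frac{i\hat k}{2\omega\gamma_\omega},\qquad\|x(w)\|=\|\zeta(y_k)\|.\tag{14}
$$
This is a wave packet emitted into the bath. We say that translates $k_1,\dots,k_n$ of $k$ are *$d$-separated before $t$* if their supports precede $t$ and are at distance at least $d$ from $t$ and from one another.

**Lemma 1.** $\|\dot\varphi(t)\|$ and $|\mu(t)|$ are bounded uniformly in $t$. For every packet $k$ and every $n$ there is a $d$ such that, for all $t>0$ and all translates that are $d$-separated before $t$,
$$
\sum_{j=1}^n\Big(\|\varphi(t)+Y_{k_j}\|^2-1-\|\zeta(y_k)\|^2\Big)^2+\sum_{j=1}^n\Big(U_t[\varphi(t)+Y_{k_j}]-U_t[\varphi(t)]\Big)^2\le M(k).\tag{15}
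$$
The constant does not depend on $n$ or $t$.

*Proof.* We realize (13), with its given function $\mu$, as a limit of finite quantum circuits.

Approximate the free field by a finite sum of thermal oscillators. Do this so that the covariances of $x$ and $\dot x$ on $[0,t]$, and of the finitely many $x(w)$ needed, converge. Take $N$ copies, with Hamiltonian $H_0$ and Gibbs state $\varrho_0$. At the times $s_l=l\varepsilon\le t$ apply the unitary operators
$$
\exp\Big\{-\frac{i\varepsilon}\hbar\Big[V({\bf x}(s_l))+\tfrac12(\mu(s_l)-\mu_0)\,{\bf x}(s_l)^2\Big]\Big\},
$$
and call the resulting state $\varrho$.

The Heisenberg operators are polynomials in ${\bf x}$ and the couplings, so every average is a finite sum of Wick graphs. A connected graph has order at most $N$, with equality exactly for melonic graphs [11]. As $N\to\infty$, averages of products of overlaps therefore factorize, and the surviving graphs sum to the Riemann-sum version of (13). Gronwall's inequality then removes the oscillator approximation and the time step. With the limits taken in this order, overlaps of the ${\bf x}(w)$ tend to inner products of the $X_w$, and $N^{-1}[\langle V({\bf x}(w))\rangle]_J\to-U_t[X_w]$.

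Unitarity preserves entropy. The relative entropy is therefore ${\cal S}(\varrho|\varrho_0)=\beta(\langle H_0\rangle_\varrho-\langle H_0\rangle_{\varrho_0})$, as in Ref. [12]. Each kick changes the energy per spin by $\varepsilon\,{\rm Re}\langle\dot\varphi,g\rangle+O(\varepsilon^2)$. Differentiating ${\cal E}$ and using $\|\varphi\|=1$ gives $\dot{\cal E}=-{\rm Re}\langle\dot\varphi,g\rangle$. Hence
$$
N^{-1}[{\cal S}(\varrho|\varrho_0)]_J\to-\beta{\cal E}(t)\le M .
$$

Add to ${\bf x}$ an independent, uncoupled field with the complex conjugate covariance. The commutators cancel, so all smearings of the sum commute. Let ${\sf X},{\sf Y}_1,\dots,{\sf Y}_n\in\mathbb R^N$ be the outcomes of measuring the smearings that correspond to $\varphi(t),Y_{k_1},\dots,Y_{k_n}$. Relative entropy decreases under measurement [13]. The law of the outcomes thus has mean relative entropy at most $MN$ with respect to the Gaussian law that they have in the free state. As $d\to\infty$, the Gaussian covariances between different outcomes tend to zero.

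We use Talagrand's inequality [14]: a law with relative entropy ${\cal S}$ with respect to a Gaussian of covariance at most $s^2$ can be coupled to it with mean square distance at most $2s^2{\cal S}$. Apply it conditionally on ${\sf X}$ and the couplings. We obtain vectors ${\sf Y}_j'$ that have the conditional Gaussian law and satisfy $\sum_j\mathbb E|{\sf Y}_j-{\sf Y}_j'|^2\le M(k)N$.

Let $\Psi(\xi)$ be $|\xi|^2/N$ or $V(\xi)/N$. Then
$$
|\Psi(\xi)-\Psi(\xi')|\le M_J\Big(1+\frac{|\xi|^2+|\xi'|^2}N\Big)^{p/2}\frac{|\xi-\xi'|}{\sqrt N}.
$$
The moments of $M_J$ are bounded uniformly in $N$, by the standard bound on the injective norm of a Gaussian tensor. The Cauchy–Schwarz inequality and factorization give
$$
\sum_j\big(\mathbb E\Psi({\sf X}+{\sf Y}_j)-\mathbb E\Psi({\sf X}+{\sf Y}'_j)\big)^2\le M(k).
$$
Now ${\sf Y}_j'$ is $\vartheta_j{\sf X}$ plus a centered Gaussian vector with independent components, independent of ${\sf X}$ and of the couplings. Also $\vartheta_j\to0$ as $d\to\infty$. Since $V$ is multilinear in distinct components, evaluating the two expectations gives (15).

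Talagrand's inequality for the single measurement $\dot{\bf x}(t)$ bounds $\|\dot\varphi(t)\|$. Finally, $\Gamma$ is integrable, ${\rm Re}B$ is an integrable function plus a delta function, and $R(t,t)=0$. So (4) bounds $\mu$. ∎

In particular, $G$ and $R$ are uniformly Lipschitz.

**(3) *Asymptotic states and the QFDT.*** To each $t_w$ attach the following data: the functions $G$, $\mu$ and $U_{t_0}(t_1,\dots,t_p)$ with all times shifted by $t_w$, and the function $e(t,s)=G(t_w+t,s)$. These data form a precompact family, for locally uniform convergence and, in the case of $\mu$, weak-$*$ convergence.

We call their limit points as $t_w\to\infty$ *asymptotic states*. They inherit the equation for $R$ and the bound $\int R(t,s)^2ds\le1/b$. Any limit of the uniform distribution of $t_w\in[0,L]$, as $L\to\infty$, gives a shift-invariant probability law on asymptotic states. Fix one such law and write $\mathbb E$ for its expectation.

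For $0<{\rm Im}\,z<\beta\hbar$ define
$$
\kappa(z)=\frac T{e^{2\lambda z}-1},\qquad F(t,z)=\int R(t,t')\kappa(z-t')\,dt' .
$$
A real argument denotes the boundary value from above. Then ${\rm Im}F(t,s)=-\hbar R(t,s)/2$ and $F(t,s+i\beta\hbar)=\overline{F(t,s)}$. For $\omega\neq0$, $\hat\kappa=i\hbar/(e^{\beta\hbar\omega}-1)$.

For ${\rm Re}\,z>t$, $F(t,z)$ is a power series in $e^{-2\lambda(z-t)}$ with no constant term. For $s<t$ the function $Q(t,s)=F(s,t)$ is real. It is bounded because $R$ is Lipschitz, and $|R|\le2/\hbar$ gives
$$
|Q(t,s)|\le Q_0(t-s),\qquad Q_0(\tau)=-\pi^{-1}\log(1-e^{-2\lambda\tau}).\tag{16}
$$
The departure from the QFDT is measured by the real symmetric kernel
$$
\Delta(t,s)=G(t,s)-F(t,s)-\overline{F(s,t)} .
$$

**Lemma 2.** Let ${\cal M}$ be a continuous symmetric kernel in $r$ times that is a shift-covariant function of the asymptotic state. Write ${\cal M}[k]={\cal M}(k,\dots,k)$. Suppose that, for every packet $k$ and every $n$,
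$$
\sum_{j=1}^n\big({\cal M}[\delta_t+k_j]-{\cal M}[\delta_t]\big)^2\le M(k)
$$
whenever the translates are sufficiently separated before $t$. Then ${\cal M}$ is almost surely a constant function.

*Proof.* Apply the hypothesis to $r$ different multiples of $k$. The same kind of bound follows for each ${\cal M}(\delta_t^{\,r-l},k_j^{\,l})$ with $1\le l\le r$, where powers denote repeated arguments.

We show by downward induction on $l$ that ${\cal M}$ vanishes almost surely when $l$ of its arguments are packets. The difference $\delta_t-\delta_{t'}$ is a limit of packets. So, by the induction hypothesis, ${\cal M}(\delta_t^{\,r-l},k^l)$ does not depend on the times in its first $r-l$ slots. For $l=r$ there is nothing to check.

The $n$ terms are therefore shifts of one random variable. Its second moment is at most $M/n$ for every $n$, so it vanishes. Polarization and a countable dense set of packets complete the induction step. The case $l=1$ is the claim. ∎

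Equations (2) and (14) give $(By_k)\hat{\ }=i\hbar\hat k/(1-e^{-\beta\hbar\omega})$. Comparison with $\hat\kappa$ shows that $\langle\varphi(s),\zeta(y_k)\rangle=-F(s,k)$. Consequently
$$
\langle Y_k,\varphi(s)\rangle=\Delta(k,s)+F(k,s),\qquad\|Y_k\|^2-\|\zeta(y_k)\|^2=\Delta(k,k).\tag{17}
$$
The term $F(k,t)$ is exponentially small when $t$ is far later than the packet. The first sum in (15) thus supplies the hypothesis of Lemma 2 for $\Delta$. Almost surely
$$
G(t,s)=c+F(t,s)+\overline{F(s,t)}\tag{18}
$$
for some constant $c$. This is the two-time form of the QFDT. Condition (5) has not been used.

The constant $c$ is almost surely positive. Indeed, $\mathbb EG(0,s)$ is positive definite. By (18) it continues to the strip as the bounded analytic function $\mathbb E[c+F(0,z)+\overline{F(0,-\bar z)}]$; boundedness is checked just below. Such a continuation is positive on the segment $(0,i\beta\hbar)$, and its mean there is $\mathbb Ec$. Hence $\mathbb Ec>0$. The same argument applies after conditioning on the invariant event $c\le0$, so that event has probability zero.

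Put $K(t,z)=c+F(t,z)$, so that $G=K+Q$ for $s<t$. The function $K(t,\cdot)$ is bounded on the edges of the strip, and hence inside it by the Phragmén–Lindelöf principle.

Let $\Psi$ be bounded and analytic in the strip, continuous on its closure, and such that $\Psi(s+i\beta\hbar)=\overline{\Psi(s)}$. Cauchy's theorem gives
$$
\frac i\hbar\int_{t_0}^t(\Psi-\bar\Psi)\,ds=\{\Psi\}_t-\{\Psi\}_{t_0},\qquad\{\Psi\}_t=\frac1\hbar\int_0^{\beta\hbar}\Psi(t+iy)\,dy.\tag{19}
$$
If $\Psi$ is a polynomial in functions $K(t_j,\cdot)$ with $t_j\le t$, then $\{\Psi\}_t$ is $\beta$ times the same polynomial evaluated at $c$. By (16) and (19), the limit
$$
\Omega(t_1,\dots,t_p)=\lim_{t_0\to-\infty}\Big[U_{t_0}(t_1,\dots,t_p)-\frac{J^2}2\Big\{\prod_jK(t_j,\cdot)\Big\}_{t_0}\Big]
$$
exists, with exponential convergence. It contains the whole effect of the remote past.

We next evaluate $U_t[\varphi(t)+Y_k]$ in an asymptotic state. Split the integral at a time $t_0$ far before the packet. Before $t_0$, the contribution of $\zeta(y_k)$ is exponentially small, uniformly in $t_w$. After $t_0$, Eqs. (17) and (18) give $z(s)=K(\delta_t+k,s)+Q(t,s)$. Using (19) and letting $t_0\to-\infty$,
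$$
U_t[\varphi(t)+Y_k]\to\Omega[\delta_t+k]+\beta f(c)-\frac2\hbar\,{\rm Im}\int_{-\infty}^t[f(z)-f(z-Q)]\,ds .
$$
The last term differs from its value at $k=0$ by at most $M\int|Q(t,s)F(k,s)|ds$. This tends to zero as the packet recedes from $t$. The second sum in (15) and Lemma 2 now show that, almost surely,
$$
\Omega\equiv u\tag{20}
$$
for some constant $u$.

**(4) *Time-translation invariance.*** We first determine $\mu$. Let ${\cal L}=m\partial_t^2+\Gamma\partial_t+\mu$. The following equations are understood after smearing in $t$ and $s$. For $t_0<s<t$, Eq. (3) gives
$$
{\cal L}G-BR^{\sf T}=p\,U_{t_0}(t,\dots,t,s)+\int_{t_0}^t\big[\Sigma(t,t')G(t',s)+f'(G(t,t'))R(s,t')\big]dt' .
$$
The equation for $R$ gives ${\cal L}F=\Sigma F+\kappa(s-t)$. Subtract the two equations and use
$$
G(t',s)-F(t',s)=\overline{K(s,t')},\qquad R=\frac i\hbar(K-\bar K).
$$
The result is
$$
{\cal L}\,\overline{K(s,t)}+\kappa(s-t)-BR^{\sf T}=\lim_{t_0\to-\infty}\Big(pU_{t_0}(t,\dots,t,s)+\frac i\hbar\int_{t_0}^t\big[f'(G(t,t'))K(s,t')-{\rm c.c.}\big]dt'\Big).
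$$

On the right, write $f'(G)=f'(K)+[f'(G)-f'(G-Q)]$. By (19) and (20), the first part gives $pu+\beta cf'(c)$. The second part is absolutely integrable by (16).

Now let $s\to-\infty$. Then $K(s,t')\to c$ boundedly, $\kappa\to-T$ and $BR^{\sf T}\to0$. We obtain
$$
c\,[\mu(t)-\Sigma_0(t)]=T+pu,\qquad 
\Sigma_0(t)=\beta f'(c)-\frac2\hbar\,{\rm Im}\int_{-\infty}^t[f'(G)-f'(G-Q)](t,s)\,ds.\tag{21}
$$

Compare the asymptotic state with any fixed time shift of it. Mark shifted quantities by a prime and differences by $\delta$. The constants $c$ and $u$ are invariant and $c>0$, so $\delta\mu=\delta\Sigma_0$. The resolvent identity reads
$$
\delta R=R\,(\delta\Sigma-\delta\mu)\,R' .
$$

For a retarded kernel $W$ define
$$
\|W\|_*^2=\mathbb E\int_{s<t}|W(t,s)|^2e^{-2\lambda(t-s)}ds .
$$
By shift invariance, one may equally integrate over $t$ at fixed $s$. By (11) and Cauchy–Schwarz, the kernel $R(t,s)e^{-\lambda(t-s)}$ has operator norm at most $(2b\lambda)^{-1/2}$ on $L^2(\mathbb R)$. Therefore
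$$
\|\delta R\|_*\le\frac{\|\delta\Sigma\|_*}{2b\lambda}+\frac{(\mathbb E\,\delta\mu^2)^{1/2}}{b\sqrt{2\lambda}} .\tag{22}
$$

The Fourier transform of $\kappa(\tau)e^{\lambda\tau}$ is $-i\hbar/(e^{\beta\hbar\omega}+1)$, whose modulus is at most $\hbar$. Apply Plancherel's theorem to $\delta F(t,\cdot)$, and use shift invariance on the part $s>t$. This gives
$$
\|\delta F\|_*^2+\mathbb E\int_{s<t}\delta Q(t,s)^2e^{2\lambda(t-s)}ds\le\hbar^2\|\delta R\|_*^2 .
$$
It follows that $\|\delta G\|_*\le2\hbar\|\delta R\|_*$. Since $|\delta\Sigma|\le(2/\hbar)f''(1)|\delta G|$, we get $\|\delta\Sigma\|_*\le AJ^2\|\delta R\|_*$.

Equation (21) gives
$$
|\delta\mu|\le\frac{AJ^2}\hbar\int_{-\infty}^t(1+Q_0)^{p-2}\big(|\delta Q|+Q_0|\delta G|\big)ds .
$$
Both $(1+Q_0)^{p-2}e^{-\lambda\tau}$ and $(1+Q_0)^{p-2}Q_0e^{\lambda\tau}$ have norm at most $A\lambda^{-1/2}$ in $L^2(0,\infty)$. Thus $(\mathbb E\,\delta\mu^2)^{1/2}\le AJ^2\lambda^{-1/2}\|\delta R\|_*$, and (22) becomes
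$$
\|\delta R\|_*\le\frac{AJ^2}{b\lambda}\|\delta R\|_* .
$$
The norm is finite, and the prefactor is less than one under (5) if $\epsilon_0$ is small. Hence $\delta R=0$. By (18) and (21), $G$ is almost surely TTI and $\mu$ is constant.

**(5) *The stationary state.*** Consider any TTI asymptotic state with constant $\mu$ that satisfies (18) and (20). Transforming (18) and the equation for $R$ gives (6).

Since $R\in L^2$, the spectral measure of $G$ is absolutely continuous apart from an atom $q\ge0$ at $\omega=0$. Therefore $G$ and $K$ tend to $q$ as $s\to-\infty$, uniformly across the strip. On the imaginary axis,
$$
{\cal G}(y)=c+2T\sum_{n\ge1}\hat R(i\nu_n)\cos\nu_ny\ \ge\ q .
$$

Apply (19) to $G(t,\cdot)$, $f'(G(t,\cdot))$ and $f(G(t,\cdot))$. This gives
$$
\chi=\beta(c-q),\qquad\int_0^\infty\Sigma=\Sigma_0-\beta f'(q),\qquad-{\cal E}=u+\frac1\hbar\int_0^{\beta\hbar}f({\cal G})\,dy,\tag{23}
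$$
where the time integrals converge as improper integrals.

Letting $z\to i0$ in (6) yields $\chi\,[\mu-\Sigma_0+\beta f'(q)]=1$. In particular $\chi>0$. Substitute this relation and $c=q+T\chi$ in (21). The result is
$$
u_\infty\equiv u+\beta f(q)=\frac1p\Big[\frac q\chi-\chi f'(q)\Big].\tag{24}
$$

Inserting the weight $e^{\nu_n(z-t)}$ in (19) shows that $\hat\Sigma(i\nu_n)$ is the $n$th cosine coefficient of the non-negative function $[f'({\cal G})-f'(q)]/\hbar$. Hence $\mu-\hat\Sigma(i\nu_n)\ge\mu-\hat\Sigma(i0)=1/\chi>0$. Equation (6) and ${\cal G}(0)=1$ then imply
$$
c\ge1-Z.\tag{25}
$$

**(6) *A threshold inequality.*** We must show that quantum fluctuations cannot carry the system below the threshold.

Put $\eta=\frac12\min(\lambda,\Lambda)$ and define $\ell$ by $e^{\eta\ell}=2^p$. Divide the line into $I_0=(-\infty,0]$ and $I_n=((n-1)\ell,n\ell]$ for $n\ge1$. Define projections on ${\cal H}$ by
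$$
P_{-1}=0,\qquad P_n={\bf 1}_{(-\infty,n\ell]}\oplus P_{n-1}^{\otimes(p-1)} .
$$
They increase strongly to the identity.

For $v=\varphi(k)$, let $a_n=\|P_nv\|^2$ and $\alpha_n=\|{\bf 1}_{I_n}\zeta(R_v)\|^2$, with $a_n=0$ for $n<0$. With $h=\sqrt{f''}$, define the non-negative numbers
$$
d_n=\alpha_nh(a_{n-1})+\int_{a_{n-1}}^{a_n}[h(a)-h(a_{n-1})]\,da .
$$

**Lemma 3.** Assume (5). If $k$ is real and supported in $[t_0,t_0+L]$, and $\|v\|\le1$, then
$$
U_{t_0}[v]+{\rm Re}\int_{t_0}^\infty R_vf'(z_v)\,ds\le\int_0^{\|v\|^2}h(a)\,da-\frac14\sum_nd_n.\tag{26}
$$
Along any family of such vectors with $\sum_nd_n\to0$, we have $v\to0$ weakly and $\int R_v^2\to0$.

*Proof.* We have $\|P_n\Phi(v)\|^2=f'(a_{n-1})$. Applying Cauchy–Schwarz in each layer $P_n-P_{n-1}$,
$$
|\langle\Phi(v),v\rangle|\le\sum_n\sqrt{(a_n-a_{n-1}-\alpha_n)\,[f'(a_{n-1})-f'(a_{n-2})]} .
$$
Bound each nonzero term by
$$
\tfrac12(a_n-a_{n-1}-\alpha_n)h(a_{n-1})+\tfrac12\frac{f'(a_{n-1})-f'(a_{n-2})}{h(a_{n-1})} .
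$$
Since $h$ is increasing, summation gives
$$
|\langle\Phi(v),v\rangle|\le\int_0^{\|v\|^2}h\,da-\frac12\sum_nd_n.\tag{27}
$$
It remains to bound the quantum correction on the right of (12) by $\frac14\sum d_n$.

In the strip $|{\rm Im}\,\omega|\le\eta$, the functions $\hat\sigma$ and $\hat\sigma/S$ are analytic, with $|\hat\sigma|\le A\sqrt b$ and $|\hat\sigma/S|\le A/\sqrt b$. The corresponding convolutions obey the same bounds on $L^2$ with the weights $e^{\pm\eta\tau}$.

Moreover $\hat\sigma^2/S=1+\tanh(\beta\hbar\omega/2)$, and the odd term maps real functions to imaginary ones. So $R_v$ is the real part of the image of $\zeta(R_v)$ under the multiplier $\hat\sigma/S$. Therefore
$$
\|R_v\|_{L^2(I_n)}\le Ab^{-1/2}\sum_{j\ge0}2^{-p|j-n|}\sqrt{\alpha_j}.\tag{28}
$$

Next we claim that, for $n\ge-1$ and $s\ge0$,
$$
\|(1-P_n)\varphi(s)\|\le Ae^{-\eta(n\ell-s)}.\tag{29}
$$
For $n=-1$ this is trivial. For $n\ge0$, the first term in (10) satisfies it with some constant $A_0\ge1$, by the weighted bound and (11).

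The projections of $\varphi$ on the spaces ${\cal H}^{(d)}$ are the successive iterates of (10), and they have norm at most one. For $\|v'\|\le1$,
$$
\|(1-P_n)\Phi(v')\|\le h(1)\,\|(1-P_{n-1})v'\| .
$$
Hence, if the $d$th iterate satisfies (29) with constant $A_d$, the next one satisfies it with
$$
A_{d+1}=A_0+2^ph(1)(2b\eta)^{-1/2}A_d .
$$
The coefficient of $A_d$ is at most $1/2$ under (5). This proves (29).

Expanding $v$ in layers, we conclude that for $s\in I_n$ and $n\ge1$,
$$
|z_v(s)|\le A\sum_{l\ge0}2^{-pl}\sqrt{a_{n+l}} .
$$
Combine this with (28), Jensen's inequality and the identity $f''(\sqrt a)=h(1)h(a)$. We find
$$
\int_0^\infty R_v^2f''(|z_v|)\,ds\le\frac{AJ}b\sum_{n,j,l}2^{-p(|j-n|+l)}\alpha_j\,h(a_{n+l}).\tag{30}
$$

Call $j$ a doubling step if $a_j>2a_{j-1}$. At a doubling step, the integral in $d_j$ gives $a_jh(a_j)\le Ad_j$. At any other step, $h(a_j)\le2^{(p-2)/2}h(a_{j-1})$. In both cases $\alpha_jh(a_j)\le Ad_j$.

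Now let $i\ge0$. If $(j,j+i]$ contains no doubling step, then $h(a_{j+i})\le2^{(p-2)i/2}h(a_j)$. Otherwise let $j'$ be the last one. Then $\alpha_j\le a_{j'}$ and $h(a_{j+i})\le2^{(p-2)i/2}h(a_{j'})$. In either case,
$$
\alpha_jh(a_{j+i})\le A\,2^{(p-2)i/2}\,(d_j+\dots+d_{j+i}).
$$
Use this in (30) with $i=(n+l-j)_+\le|j-n|+l$. The geometric sums converge. The right side of (12) is therefore at most $(A\hbar J/b)\sum d_n$, which is at most $\frac14\sum d_n$ under (5). Together with (27), this proves (26).

Finally, suppose that $\sum d_n\to0$. Induction on $n$ gives $a_n\to0$ for each $n$, so $v\to0$ weakly. For any $\varepsilon>0$, separating the terms with $a_n\le\varepsilon$ gives
$$
\sum_n\alpha_n\le\varepsilon+\frac A{h(\varepsilon)}\sum_nd_n .
$$
By (11), $\int R_v^2\to0$. ∎

Taking $v=\varphi(t)$ and $t_0=t$ gives, at all times,
$$
-{\cal E}(t)\le\int_0^1h\,da=J\sqrt{2(p-1)/p}.\tag{31}
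$$

**(7) *Marginality, loss of memory and effective temperature.*** Let $t_w\to\infty$ along a sequence that converges to a state of the kind considered in step (5). Apply Lemma 3 with
$$
t_0=t_w,\qquad v=\frac1L\int_{t_w}^{t_w+L}\varphi(t)\,dt ,
$$
and let $t_w\to\infty$ and then $L\to\infty$.

In this limit $\|v\|^2\to q$. Inside the window, $z_v\to q$ uniformly. There $LR_v$ is a bounded partial integral of $R_{\rm st}$, so the integral on the left of (26) tends to $\chi f'(q)$.

The window averages of $K$ at $t_0+iy$ tend to $q$, and the contribution of $Q$ is $O(1/L)$. Hence (20) gives $U_{t_0}[v]\to u_\infty$. With (24), inequality (26) becomes
$$
\frac qp\Big[\frac1\chi+\chi f''(q)\Big]\le\frac{2q}p\sqrt{f''(q)}-\frac14\limsup\sum_nd_n .
$$
By the inequality between arithmetic and geometric means, the left side is at least $(2q/p)\sqrt{f''(q)}$. Therefore $\sum d_n\to0$, and either $q=0$ or $\chi^2f''(q)=1$.

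In both cases (24) gives $u_\infty=(p-2)\chi J^2q^{p-1}/2$, and (8) follows from (23). Since $u_\infty\ge0$, Jensen's inequality gives $-{\cal E}\ge\beta[f(c)-f(q)]$. Combining this with (25) and (31) proves the lower bound in (7).

By Lemma 3, $v\to0$ weakly and $\int R_L^2\to0$. The numerator in (9) differs from $U_{t_0}[v]$ by at most $M\int R_L^2$, so it tends to $u_\infty$. The denominator equals $f(C_L(t_w))-f(C_L(0))$, which tends to $f(q)$. This proves (9).

To show loss of memory, fix $s$ and let $e_L$ be the mean of $e(t,s)$ over $0\le t\le L$. Weak convergence of $v$ gives $e_L\to0$. For any bounded function $w$ on $[0,L]$, Cauchy–Schwarz in ${\cal H}$ gives $|\int\bar w\,e\,dt|^2\le\iint\bar w\,G\,w$. Choose $w=(e-e_L)/L$, which has zero integral and modulus at most $2/L$. Then
$$
\Big(\frac1L\int_0^L|e-e_L|^2dt\Big)^2\le\frac4{L^2}\iint_{[0,L]^2}|G-q|\ \longrightarrow\ 0 .
$$
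Thus the time average of $|e|^2$ tends to zero almost surely. By shift invariance $\mathbb E|e(0,s)|^2=0$, so $e\equiv0$ almost surely.

Equations (18) and (20), TTI, constancy of $\mu$ and $e\equiv0$ are closed conditions. They hold on the closure of the union of the supports of all the limit laws. By compactness, the distance from the data at $t_w$ to this closed set tends to zero in time average. It therefore tends to zero outside a set ${\cal N}$ of density zero. Steps (5) and (7) apply to every limit point reached outside ${\cal N}$, which completes the proof of the theorem. ∎

In summary, the stationary regime, the marginal plateau, weak ergodicity breaking and the value of $T_{\rm eff}$ all follow from the real-time equations at strong friction. The second law confines the violation of the QFDT to the remote past. The threshold inequality then leaves room only for marginal states with no memory of any fixed time. In these states
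$$
T_{\rm eff}=\frac{J}{p-2}\sqrt{\frac{p(p-1)}2}\;q^{p/2},
$$
so quantum fluctuations enter the effective temperature only through $q$.

The theorem does not cover $T=0$ or weak friction, although relation (18) holds for every $T>0$ and $\gamma>0$. Equation (9) fixes a weighted mean of the fluctuation-dissipation ratio, not its pointwise value. We have not determined the scaling form of the aging correlation or the exact transition line, and we have not proved uniqueness of the marginal solution or removed the exceptional set ${\cal N}$.
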